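\documentclass[11pt,oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Singularities of spaces of rational curves]{On singularities of spaces of rational curves on very general Fano hypersurfaces}
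\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subseteq\PP^n$ be a very general complex hypersurface of degree $d$. Starr proved that the Kontsevich stack of rational curves of degree $e$ on $X$ has canonical singularities if $e\le n-d$.

We show that if $d$ is large and $n\ge d+120d^{3/4}$, then this stack has canonical singularities for every $e$. We also show that if $2\le n-d\le\sqrt{d/2-1}$, then it has non-canonical singularities for all large $e$. The threshold for canonical singularities in all degrees is therefore $n=(1+o(1))d$.

The main step is an estimate for the second order obstructions which holds at every rational curve on $X$. It also bounds the dimension of the locus of non-free curves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

\subsubsection{Spaces of rational curves}
Let $X\subseteq\PP^n$ be a smooth complex hypersurface of degree $d\le n$. Write $\Mor_e(\PP^1,X)$ for the scheme of morphisms $\PP^1\to X$ of degree $e$, and $\Mbar_{0,p}(X,e)$ for the Kontsevich stack of $p$-pointed stable maps of genus $0$ and degree $e$. Each is locally cut out of the corresponding smooth space for $\PP^n$ by $de+1$ equations.

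For general $X$, these spaces are irreducible local complete intersections of the expected dimension in almost the whole Fano range. This was proved by Harris, Roth and Starr \cite{HRS04} for $n$ larger than about $2d$, by Beheshti and Kumar \cite{BK13} for $n$ larger than about $3d/2$, and by Riedl and Yang \cite{RY19} for $n\ge d+2$.

\subsubsection{Their singularities}
Much less is known about the singularities of these spaces. We mention two lines of work.
\begin{enumerate}
\item \textbf{Curves of small degree.} In his study of the Kodaira dimension of spaces of rational curves, Starr \cite{Sta03} showed that $\Mbar_{0,0}(X,e)$ has canonical singularities if $X$ is general and $d+e\le n$. For a given $X$ this covers finitely many degrees.
\item \textbf{Hypersurfaces of large dimension.} Using the circle method, Browning and Sawin \cite{BS23} bounded the locus of non-free curves, and Glas and Hase-Liu \cite{GHL24} showed that spaces of maps of large degree from a smooth curve to $X$ have terminal singularities. These results apply to every smooth $X$, but require $n$ to be exponential in $d$. Hase-Liu has since developed a function field circle method that works in a range quadratic in $d$; see the account in \cite{Mis26}.
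\end{enumerate}
This leaves the following question open.

\begin{question}\label{que:main}
For which $n$ and $d$ does a very general hypersurface $X\subseteq\PP^n$ of degree $d$ have the property that $\Mbar_{0,0}(X,e)$ has canonical singularities for all $e$? Does this hold throughout the range $n\ge d+2$?
\end{question}

We answer the first part asymptotically, and the second part in the negative.

\subsection{Main results}
We call $X=\{f=0\}$ \emph{very general} if the coefficients of $f$ are algebraically independent over $\Q$. Such a hypersurface is smooth.

\begin{defn}[\cite{AA16}]A morphism is \emph{(FRS)} if it is flat and its fibers are reduced with rational singularities.
\end{defn}

\begin{theorem}[Section \ref{sec:proofs}]\label{thm:A}
Let $X\subseteq\PP^n$ be a very general hypersurface of degree $d$, and assume that
\begin{equation}\label{eq:range}
n+1-d>60(n+1)d^{-1/4}.
\end{equation}
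This is the case if $d\ge120^4$ and $n\ge d+120d^{3/4}$. Then for every $e\ge1$:
\begin{enumerate}
\item The evaluation map $\ev:\Mor_e(\PP^1,X)\to X$, $u\mapsto u(\infty)$, is (FRS).
\item For every $p\ge0$, the stack $\Mbar_{0,p}(X,e)$ is a normal local complete intersection with canonical singularities.
\end{enumerate}
\end{theorem}

Some lower bound on $n-d$ growing like a power of $d$ is necessary.

\begin{theorem}[Section \ref{sec:small}]\label{thm:B}
Let $X\subseteq\PP^n$ be a very general hypersurface of degree $d$, where $2\le n-d\le\sqrt{d/2-1}$. Then for every $e\ge2n$, neither $\Mor_e(\PP^1,X)$ nor $\Mbar_{0,0}(X,e)$ has canonical singularities.
\end{theorem}

A map $u:\PP^1\to X$ is \emph{free} if $H^1(u^*T_X\otimes\cO_{\PP^1}(-1))=0$. The estimates behind Theorem \ref{thm:A} show that every rational curve on $X$ is close to being free, and that non-free curves are scarce.

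\begin{theorem}[Section \ref{sec:proofs}]\label{thm:C}
Let $X\subseteq\PP^n$ be a very general hypersurface of degree $d$ with $3\le d\le n$, and let $e\ge1$.
\begin{enumerate}
\item Every $u\in\Mor_e(\PP^1,X)$ satisfies $h^1(u^*T_X\otimes\cO_{\PP^1}(-1))\le60(n+1)d^{-1/4}e$.
\item The non-free locus in $\Mor_e(\PP^1,X)$ has dimension at most $60(n+1)d^{-1/4}e+n$.
\end{enumerate}
\end{theorem}

For comparison, the expected dimension of $\Mor_e(\PP^1,X)$ is $(n+1-d)e+n-1$.

\subsection{Further discussion of the main results}
Theorem \ref{thm:A} cannot hold for all smooth hypersurfaces. Indeed, when $d>(n+1)/2$, a hypersurface containing a linear space of half its dimension has families of rational curves of excess dimension (see \cite[Section 3]{RY19}).

Our positive results are asymptotic in $d$. We have not optimized the constants, and \eqref{eq:range} can only hold when $d>60^4$. Theorems \ref{thm:A} and \ref{thm:B} determine the leading term of the threshold in Question \ref{que:main}, but not the order of the second term.

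\begin{question}
Is there a constant $C$ such that the conclusions of Theorem \ref{thm:A} hold whenever $n\ge d+C\sqrt d$?
\end{question}

\subsection{Methods and main ideas of the proofs}
The fiber of $\ev$ through a curve $u$ is defined by $de$ equations in $(n+1)e$ variables. By degenerating these equations to linear and quadratic ones, we reduce Theorem \ref{thm:A} to a lower bound on the rank of a Hessian $\cH_\alpha$, for each linear relation $\alpha$ among their differentials (Proposition \ref{prop:criterion}). We view $\cH_\alpha$ as a matrix of $e\times e$ blocks and proceed in three steps.
\begin{enumerate}
\item We show that a single block can be changed by a matrix of nearly full rank, by adding to $f$ a form whose coefficients are polynomials on $\PP^1$ of degree much smaller than $e$. The main point is Proposition \ref{prop:diagonal}, which rests on the theorems of Macaulay, Green and Gotzmann.
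\item As in the work of Clemens, Ein and Voisin \cite{Cle86,Ein88,Voi96}, we use the fact that a curve on a very general hypersurface follows every deformation of $f$. Along such a deformation, every submatrix of $\cH_\alpha$ keeps its rank. Together with (1), this shows that for most upper left submatrices, the last block row and the last block column together contribute nearly $e$ to the rank.
\item We add these contributions over a band near the diagonal, and find that $\cH_\alpha$ has nearly full rank.
\end{enumerate}
Ranks of rectangular block matrices, as functions of the numbers of block rows and block columns, were used for a different purpose by Derksen and Makam \cite{DM17}.

\subsection{Conventions}
\begin{itemize}
\item We work over $\C$ and write $N=n+1$. Singularities of a stack are those of its smooth charts.
\item $S=\bigoplus_jS_j=\C[x_1,\dots,x_N]$.
\item $P_j$ is the space of polynomials in $t$ of degree at most $j$. We identify it with $H^0(\cO_{\PP^1}(j))$.
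\item For $z\in P_i$ and $\alpha\in P_j^*$, we define $z\alpha\in P_{j-i}^*$ by $(z\alpha)(h)=\alpha(zh)$.
\end{itemize}

\section{Preliminaries}

\subsection{Rational singularities and jet schemes}
A normal local complete intersection has canonical singularities if and only if it has rational singularities \cite[Corollary 5.24]{KM98}. We write $J_l(Y)$ for the $l$-th jet scheme of $Y$, whose points are the $\C[s]/(s^{l+1})$-points of $Y$.

\begin{thm}[\cite{Elk78}]\label{thm:Elkik}
Let $Y\to B$ be a flat morphism of $\C$-schemes of finite type.
\begin{enumerate}
\item The set of points of $Y$ at which the fiber has a rational singularity is open.
\item If $B$ and all the fibers have rational singularities, then so does $Y$.
\end{enumerate}
\end{thm}

\begin{thm}[\cite{Mus01}]\label{thm:Mustata}
An integral local complete intersection $Y$ has rational singularities if and only if $J_l(Y)$ is irreducible for all $l$.
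\end{thm}

\subsection{A criterion in terms of Hessians}
Let $\Theta:\A^A\to\A^B$ be a polynomial map with $\Theta(0)=0$, and let $D$ be its differential at $0$. An \emph{obstruction} is a nonzero linear form $\alpha$ on $\C^B$ with $\alpha\circ D=0$. We denote by $\cH_\alpha$ the Hessian of the function $(v,\beta)\mapsto\beta(\Theta(v))$ on $\C^A\oplus(\C^B)^*$ at its critical point $(0,\alpha)$.

The proof of the next proposition combines degeneration by weights, as in \cite{AA16}, with jet schemes and a Fourier count, as in \cite[Sections 2 and 6]{GH}.

\begin{prop}\label{prop:criterion}
Assume that $\rk\cH_\alpha>2B$ for every obstruction $\alpha$. Then near $0$, the scheme $\Theta^{-1}(0)$ has codimension $B$ and has rational singularities.
\end{prop}

\begin{proof}
Let $h=B-\rk D$. We may assume that $h>0$. Choose linear coordinates $(v',v'')$ on the source and linear coordinates on the target, such that $\Theta=(\Theta',\Theta'')$ has linear part $(v',0)$. Let $Q=(Q_1,\dots,Q_h)$ be the quadratic part of $\Theta''(0,v'')$. The obstructions are the nonzero vectors $\alpha\in\C^h$, and
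\[
\rk\cH_\alpha=2\rk D+\rk(\alpha\cdot Q).
\]
Thus every nontrivial linear combination of the $Q_i$ has rank at least $2h+1$.

The family
\[
\bigl(\epsilon^{-3}\Theta'(\epsilon^3v',\epsilon^2v''),\ \epsilon^{-4}\Theta''(\epsilon^3v',\epsilon^2v'')\bigr)
\]
is polynomial in $\epsilon$, is isomorphic to $\Theta$ for $\epsilon\ne0$, and equals $(v',Q(v''))$ at $\epsilon=0$. By Theorem \ref{thm:Elkik}(1), it suffices to show that $Y=\{Q=0\}$ has codimension $h$ and rational singularities.

Fix $l$, and let $\nu$ be the number of variables $v''$. Specialize $Q$ to a finite field of odd characteristic, preserving the rank condition as well as the dimensions of the geometric components of $J_l(Y)$. Let $\mathbb F_q$ be any finite extension of this field, let $R=\mathbb F_q[s]/(s^{l+1})$, and let $\psi$ be an additive character of $R$ which is nontrivial on $s^lR$. Then
\[
\frac{|Y(R)|}{|R|^{\nu-h}}=\sum_{\alpha\in R^h}\frac1{|R|^{\nu}}\sum_{v\in R^\nu}\psi(\alpha\cdot Q(v)).
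\]
For $1\le i\le l+1$ there are at most $q^{ih}$ vectors $\alpha=s^{l+1-i}\alpha'$ with $\alpha'\not\equiv0\bmod s$. The form $\alpha'\cdot Q$ can be diagonalized with at least $2h+1$ unit coefficients, so each such $\alpha$ contributes at most $q^{-i(2h+1)/2}$ in absolute value. The sum is therefore $1+O_l(q^{-1/2})$.

By the Lang--Weil estimates, $J_l(Y)$ has dimension $(l+1)(\nu-h)$ and a unique component of this dimension. It has no smaller components, since it is defined by $(l+1)h$ equations. Taking $l=0,1$, we see that $Y$ is an irreducible, generically smooth complete intersection, and hence is integral. Now apply Theorem \ref{thm:Mustata}.
\end{proof}

\subsection{Growth of Hilbert functions}
We need the following special cases of the theorems of Macaulay, Green and Gotzmann, respectively.

\begin{thm}[{see \cite{Gre89} and \cite[Sections 4.2, 4.3]{BH98}}]\label{thm:MGG}
Let $K$ be a field of characteristic $0$, let $A=K[x_1,\dots,x_N]/I$ with $I$ homogeneous, and assume that $\dim A_j\le j$ for some $j\ge1$.
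\begin{enumerate}
\item $\dim A_{j+1}\le\dim A_j$.
\item $A_j=\ell A_{j-1}$ for a general linear form $\ell$.
\item If $\dim A_{j+1}=\dim A_j$, then $I_j$ generates $I_{j+1}$, and $K[x_1,\dots,x_N]/(I_j)$ has dimension $\dim A_j$ in every degree $\ge j$.
\end{enumerate}
\end{thm}

\section{Obstructions for rational curves}\label{sec:obstructions}

\subsection{Formulation of the main estimate}\label{subsec:setup}
Let $X=\{f=0\}$ be very general, with $3\le d\le n$. Represent a map $\PP^1\to X$ of degree $e\ge1$ by a vector $u\in P_e^N$ which has no zero on $\PP^1$ and satisfies $f(u)=0$. For $g\in S\otimes\C[t]$ and $v,w\in\C[t]^N$ we abbreviate
\[
g'(v)=\sum_i\frac{\partial g}{\partial x_i}(u)\,v_i,\qquad
g''(v,w)=\sum_{i,j}\frac{\partial^2g}{\partial x_i\partial x_j}(u)\,v_iw_j,
\]
and similarly for $g'''$. The fiber of $\ev$ through $u$ is an open subscheme of $\Theta^{-1}(0)$, where
\[
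\Theta:P_{e-1}^N\to P_{de-1},\qquad\Theta(v)=f(u+v).
\]
The differential of $\Theta$ at $0$ is $D(v)=f'(v)$. By the Euler sequence and the normal sequence of $X$, its cokernel is $H^1(u^*T_X\otimes\cO_{\PP^1}(-1))$. The Hessian attached to an obstruction $\alpha$ is the following form on the space $P_{e-1}^N\oplus P_{de-1}^*$, which has dimension $(N+d)e$:
\begin{equation}\label{eq:Hessian}
\cH_\alpha\bigl((v,\beta),(w,\gamma)\bigr)=\alpha(f''(v,w))+\beta(f'(w))+\gamma(f'(v)).
\end{equation}

\begin{thm}\label{thm:estimate}
For every $u$ as above, the cokernel of $D$ has dimension at most $60Nd^{-1/4}e$. The same bound holds for the dimension of the kernel of $\cH_\alpha$, for every obstruction $\alpha$.
\end{thm}

The theorem is trivial if $d<192$, since then $60d^{-1/4}>2$. In the rest of Sections \ref{sec:obstructions} and \ref{sec:rank} we fix $u$, assume that $d\ge192$, and set
\[
k=\lfloor\sqrt{d/3}\rfloor,\qquad m=\lfloor e/k\rfloor.
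\]
Thus
\begin{equation}\label{eq:parameters}
k\ge8,\qquad k\ge\sqrt d/2,\qquad 3k^2\le d<N,\qquad km\le e<k(m+1).
\end{equation}
The value $m=0$ is allowed.

\subsection{Restriction to a finite scheme}\label{subsec:finite}
Let $Z\subset\PP^1$ be a finite subscheme and let $R=H^0(\cO_Z)$. A trivialization of $\cO_{\PP^1}(1)$ along $Z$ gives restriction maps $P_j\to R$ which are compatible with multiplication. Let $\ell\in S_1$ be general, so that $a=\ell(u)$ is a unit in $R$. Set
\[
\Lambda_j=\{g(u)/a^j:\ g\in S_j\otimes P_m\}\subseteq R.
\]
Then $\Lambda_0\subseteq\Lambda_1\subseteq\cdots$, and $\dim\Lambda_j$ does not depend on $\ell$. The next lemma says that if this sequence stays small for a long time, it cannot jump afterwards.

\begin{lem}\label{lem:growth}
Let $j_1=d-k-1$. If $\dim\Lambda_{j_1}\le e$, then $\dim\Lambda_{d-1}-\dim\Lambda_{j_1}\le e/k$.
\end{lem}

\begin{proof}
\emph{Step 1: a sheaf of algebras.} Write $\cO=\cO_{\PP^1}$. Let $\mathcal K_j$ be the kernel of the map $S_j\otimes\cO\to\cO_Z$ given by $g\mapsto g(u)/a^j$. It is a direct sum of line bundles, and it does not depend on $\ell$. Let $\mathcal I_j\subseteq\mathcal K_j$ be the sum of the summands of degree $\ge-m$. Equivalently, $\mathcal I_j(m)$ is the subsheaf generated by the global sections of $\mathcal K_j(m)$. Hence $\bigoplus_j\mathcal I_j$ is a sheaf of ideals in $S\otimes\cO$. Let $\cM=\bigoplus_j\cM_j$ be the quotient.

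There is an exact sequence
\[
0\to\mathcal K_j/\mathcal I_j\to\cM_j\to\cO_Z,
\]
whose first term is a sum of line bundles of degree $<-m$. Also $H^1(\mathcal I_j(m))=0$. It follows that $H^0(\cM_j(m))\simeq\Lambda_j$, and that the torsion of $\cM_j$ embeds in $\cO_Z$. Let $\rho_j$ be the rank of $\cM_j$. Since $\cM_j$ is globally generated,
\[
\dim\Lambda_j=\chi(\cM_j(m))\ge\rho_j(m+1).
\]
In particular $\rho_k<k$, and every fiber of $\cM_k$ has dimension at most $\rho_k+1\le k$. By Theorem \ref{thm:MGG}(1) over $\C(t)$, the sequence $\rho_j$ is non-increasing for $j\ge k$.

\emph{Step 2: multiplication by $\ell$.} Let $\mathcal C_j=\cM_j/\ell\cM_{j-1}$. By Theorem \ref{thm:MGG}(2) over $\C(t)$, the sheaf $\mathcal C_k$ has finite support. Apply the same statement to the fibers of $\cM$ over this support. By Nakayama's lemma, a general $\ell'\in S_1$ then satisfies
\begin{equation}\label{eq:twoforms}
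\cM_j=\ell\cM_{j-1}+\ell'\cM_{j-1}
\end{equation}
for $j=k$, and therefore for all $j\ge k$. So $\ell':\mathcal C_{j-1}\to\mathcal C_j$ is surjective, and the lengths $c_j$ of the $\mathcal C_j$ are finite and non-increasing for $j\ge k$.

Call $j$ \emph{stable} if $k<j\le j_1$ and $\rho_j=\rho_{j-1}$. For stable $j$, the map $\ell:\cM_{j-1}\to\cM_j$ is generically bijective. It is also injective on torsion, since $a$ is a unit on $Z$. Hence it is injective, and $\dim\Lambda_j-\dim\Lambda_{j-1}=c_j$.

The rank drops fewer than $k$ times, so there are at least $j_1-2k\ge2k^2$ stable indices. The last one, $j_2$, therefore satisfies
\[
d-1-j_2\le2k,\qquad c_{j_2}\le\frac e{2k^2}.
\]

\emph{Step 3: persistence.} Let $\cM'$ be the quotient of $S\otimes\cO$ by the ideal generated by the $\mathcal I_j$ with $j\le j_2$. It agrees with $\cM$ in degrees $\le j_2$. By Theorem \ref{thm:MGG}(3), applied in degree $j_2-1$, the rank of $\cM'_j$ is constant for $j\ge j_2$. The algebra $\cM'$ also satisfies \eqref{eq:twoforms}. So for $j>j_2$, the cokernel of $\ell:\cM'_{j-1}\to\cM'_j$ has length at most $c_{j_2}$, and its kernel is torsion. Thus
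\[
\chi(\cM'_j(m))\le\chi(\cM'_{j-1}(m))+c_{j_2}.
\]
The map $S_{d-1}\otimes\cO\to\cO_Z$ factors through the globally generated sheaf $\cM'_{d-1}$. Consequently
\[
\dim\Lambda_{d-1}\le\chi(\cM'_{d-1}(m))\le\dim\Lambda_{j_2}+2kc_{j_2}\le\dim\Lambda_{j_1}+e/k.\qedhere
\]
\end{proof}

\subsection{A diagonal multiple of an obstruction}

\begin{prop}\label{prop:diagonal}
Let $\alpha$ be an obstruction. There exist $G\in S_{d-2}\otimes P_m$, a set $\Gamma\subset\C$ of $e$ points, and nonzero numbers $c_x$ for $x\in\Gamma$, such that
\[
\alpha(G(u)h)=\sum_{x\in\Gamma}c_xh(x)\qquad\text{for all }h\in P_{2e-1-m}.
\]
\end{prop}

\begin{proof}
For $0\le j\le d-1$ set
\[
U_j=\{g(u):g\in S_j\otimes P_m\}\subseteq P_{je+m},\qquad A_j=U_j\alpha\subseteq P_{(d-j)e-1-m}^*.
\]
For general $\ell\in S_1$, the polynomial $a=\ell(u)$ has $e$ distinct roots, which form a set $\Gamma_\ell$. For $j\le d-2$, the kernel of $a:A_j\to A_{j+1}$ consists of those elements of $A_j$ which have the form $h\mapsto\sum_{x\in\Gamma_\ell}c_xh(x)$. The coefficients $c_x$ are unique, because $(d-j)e-1-m\ge e-1$.

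\emph{Step 1: it suffices to show that $a:A_{d-2}\to A_{d-1}$ is not injective for general $\ell$.} Assume this. The kernels then form a nonzero vector bundle over a dense open set $B\subseteq S_1$. The incidence variety
\[
I=\{(\ell,x)\in B\times\A^1:\ell(u(x))=0\}
\]
is finite \'etale over $B$. It is irreducible, being open in a vector bundle over $\A^1$. The coefficient $c_x$ defines a linear form on the pullback of the kernel bundle to $I$, and this form is not identically zero. So it is nonzero at every point of $I$ above a general $\ell$. For such $\ell$, a general element of the kernel has all its coefficients nonzero, as required.

From now on we assume that $a:A_{d-2}\to A_{d-1}$ is injective for general $\ell$, and derive a contradiction.

\emph{Step 2: $\alpha$ factors through a short finite scheme.} Choose $b=\ell'(u)$ coprime to $a$. If $\beta\in A_j$ is nonzero and $a\beta=0$, then $b^{d-2-j}\beta$ is a nonzero element of $A_{d-2}$ killed by $a$. Hence all the maps $a:A_j\to A_{j+1}$ are injective, and
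\[
\dim A_j\le\dim A_{d-1}\le e.
\]
Since $m<e$, the sum $\sum_{i=0}^ka^ib^{k-i}P_m\subseteq U_k$ is direct. Its dimension is $(k+1)(m+1)>e$, so some nonzero element of $U_k$ kills $\alpha$.

Let $\nu\le ke+m$ be minimal such that $z\alpha=0$ for some nonzero $z\in P_\nu$, and let $Z\subset\PP^1$ be the divisor of $z$, which has degree $\nu$. We use the notation of Subsection \ref{subsec:finite} for $Z$. The functional $\alpha$ comes from a functional $\bar\alpha$ on $R$. By minimality, $\bar\alpha$ vanishes on no nonzero ideal of $R$.

The restriction map $P_j\to R$ is surjective for $j\ge\nu-1$, and injective for $j\le\nu-1$. For $j_1=d-k-1$ we have $(d-j_1)e-1-m\ge\nu-1$. So an element of $U_{j_1}$ kills $\alpha$ exactly when it vanishes on $Z$. This gives $\Lambda_{j_1}\simeq A_{j_1}$, and in particular $\dim\Lambda_{j_1}\le e$. Under this isomorphism, the injective map $a^k:A_{j_1}\to A_{d-1}$ becomes the restriction of
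\[
\pi:R\to P_{e-1-m}^*,\qquad\pi(\xi)(h)=\bar\alpha(\xi a^{d-1}h).
\]
Thus $\pi$ is injective on $\Lambda_{j_1}$.

\emph{Step 3: the contradiction.} Since $X$ is smooth and $u$ has no zero, some linear combination $F$ of the polynomials $\frac{\partial f}{\partial x_i}(u)$ is a unit in $R$. As $\alpha$ is an obstruction, $\alpha(FP_{e-1})=0$. Hence $P_{e-1}\to R$ is not surjective, so $\nu>e$ and $P_m\to R$ is injective.

It follows that $(F/a^{d-1})P_m$ is a subspace of $\Lambda_{d-1}$ of dimension $m+1>e/k$, on which $\pi$ vanishes. By Lemma \ref{lem:growth}, it meets $\Lambda_{j_1}$ nontrivially. This contradicts Step 2.
\end{proof}

\section{Rank estimates}\label{sec:rank}

In this section we prove Theorem \ref{thm:estimate}. Set $\mu=4m$, so that $\mu<e$.

\subsection{Summation over a band}
Let $r$ and $r'$ be functions of two integer variables. Write
\[
\Delta_1r(i,j)=r(i,j)-r(i-1,j),\qquad\Delta_2r(i,j)=r(i,j)-r(i,j-1).
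\]
We call a pair $(i,j)$ with $1\le i<j$ \emph{deficient} if
\[
\Delta_1r(i,j)+\Delta_2r'(i,j)<e-7m.
\]

\begin{lem}\label{lem:band}
Let $0\le L\le N$. Let $r,r':\{0,\dots,L\}^2\to\mathbb Z$ be non-decreasing in each variable, with $|r-r'|\le N\mu$. If there are at most $4Nk$ deficient pairs, then
\[
r(L,L)-r(0,0)\ge\Bigl(L-\frac{13N}{\sqrt k}\Bigr)e.
\]
\end{lem}

\begin{proof}
Let $\omega=\lfloor N/\sqrt k\rfloor$, and let $\Sigma$ be the set of pairs $1\le i<j\le L$ with $j-i\le\omega$. It has at least $\omega(L-\omega)$ elements. For fixed $i$, the sum of $\Delta_2(r'-r)$ over $\Sigma$ telescopes, and is at most $2N\mu$. Therefore
\[
\sum_\Sigma(\Delta_1r+\Delta_2r)\ge(e-7m)\bigl(\omega(L-\omega)-4Nk\bigr)-2LN\mu.
\]
The left side is a sum of increments of $r$ along distinct edges of the grid. Each of these edges joins two diagonals $j-i=c$ and $j-i=c+1$ with $0\le c\le\omega$. For fixed $c$, all such edges lie on one increasing path. So the left side is at most $(\omega+1)(r(L,L)-r(0,0))$. Dividing by $\omega+1>N/\sqrt k$ and using $m\le e/k$, we get
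\[
\frac{r(L,L)-r(0,0)}e\ge L-\frac{7N}k-\frac N{\sqrt k}-\sqrt k-4k^{3/2}-\frac{8N}{\sqrt k}.
\]
The lemma now follows from \eqref{eq:parameters}.
\end{proof}

The next lemma will be used to count deficient pairs. We order pairs coordinatewise.

\begin{lem}\label{lem:count}
Let $\mathcal P$ be a finite set of pairs, let $T=\bigoplus_{(i,j)\in\mathcal P}T_{ij}$ be a vector space, and let $E$ be a vector space of dimension at most $4Ne$. Assume we are given bilinear pairings
\[
\langle\ ,\ \rangle:T\times(S_d\otimes P_\mu)\to\C,\qquad[\ ,\ ]:T\times E\to\C,
\]
and elements $g_{ij}\in S_d\otimes P_{3m}$ for $(i,j)\in\mathcal P$, with the following properties.
\begin{enumerate}
\item For all $\dot f\in S_d$ and $s\in P_\mu$ there is $\eta\in E$ with $\langle\tau,s\dot f\rangle+[\tau,\eta]=0$ for all $\tau\in T$.
\item $\langle T_{i'j'},P_mg_{ij}\rangle=0$ unless $(i',j')\ge(i,j)$.
\item $\langle T_{ij},sg_{ij}\rangle\ne0$ for every nonzero $s\in P_m$.
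\end{enumerate}
Then $|\mathcal P|\le4Nk$.
\end{lem}

\begin{proof}
Consider the map $\bigoplus_{\mathcal P}P_m\to T^*$ which sends $(s_{ij})$ to $\langle\,\cdot\,,\sum s_{ij}g_{ij}\rangle$. By (1), its rank is at most $\dim E$. It is injective: choose a minimal $(i,j)$ with $s_{ij}\ne0$, restrict to $T_{ij}$, and use (2) and (3). Hence $|\mathcal P|(m+1)\le4Ne$.
\end{proof}

\subsection{Derivations and linear forms vanishing on the curve}\label{subsec:derivations}
We let a derivation $\partial$ of the field $\C$ act coefficientwise on polynomials, matrices and functionals, using monomial bases. The coefficients of $f$ are algebraically independent over $\Q$, so for every $\dot f\in S_d$ there is a derivation with $\partial f=\dot f$. We then write $\dot u=\partial u\in P_e^N$.

Choose a maximal set $I$ of indices for which the map
\[
P_m^I\to P_{e+m},\qquad(s_i)\mapsto\sum_{i\in I}s_iu_i,
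\]
is injective. Then $|I|(m+1)\le e+m+1$, so $|I|\le k$. Put $M=N-k$, and renumber the coordinates so that all indices in $I$ exceed $M$. By maximality, for each $i\le M$ there is a linear form
\[
\lambda_i=q_ix_i+\sum_{l>M}q_{il}x_l\in S_1\otimes P_m,\qquad\text{with }\lambda_i(u)=0\text{ and }q_i\ne0.
\]
For $j\le M$, we regard $P_c^j$ as the space of vectors in $P_c^N$ supported on the first $j$ coordinates. Every such vector $v$ satisfies $\lambda_i(v)=q_iv_i$.

\subsection{The rank of the differential}
Set $M_0=\min(d,M)$, and note that $M_0\ge d-k$.

\begin{prop}\label{prop:differential}
The restriction of $D$ to $P_{e-1}^{M_0}$ has rank at least $(M_0-13N/\sqrt k)e$.
\end{prop}

\begin{proof}
Choose $\ell_0,\ell_1\in S_1$ with rational coefficients, such that $a=\ell_0(u)$ has degree $e$ and is coprime to $b=\ell_1(u)$. For $0\le i,j\le M_0$, let $r(i,j)$ be the rank of
\[
f':P_{e-1}^j\to\C[t]/(a^i),
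\]
and let $r'(i,j)$ be the rank of its restriction to $P_{e-1-\mu}^j$. These functions are non-decreasing and differ by at most $N\mu$. By Lemma \ref{lem:band}, it suffices to bound the set $\mathcal P$ of deficient pairs. We do so using Lemma \ref{lem:count}.

Let $V_{ij}$ be the space of functionals on $\C[t]/(a^i)$ which vanish on $f'(P_{e-1}^j)$, and let
\[
W_{ij}=\{w\in P_{e-1-\mu}^j:\ a^i\mid f'(w)\},\qquad T_{ij}=V_{ij}\otimes W_{ij},\qquad E=P_{e+\mu}^N.
\]
For $\beta\in V_{ij}$ and $w\in W_{ij}$, write $f'(w)=a^ih$ and set
\[
\langle\beta\otimes w,g\rangle=\beta(g'(w)),\qquad
[\beta\otimes w,y]=\beta\bigl(f''(y,w)-ia^{i-1}\ell_0(y)h\bigr).
\]
Let $s\in P_\mu$ and $\partial f=\dot f$. Applying $\partial$ to $f'(sw)=a^ish$ gives
\[
s\dot f'(w)+f''(s\dot u,w)+f'(\partial(sw))=ia^{i-1}\ell_0(s\dot u)h+a^i\partial(sh).
\]
The functional $\beta$ kills the last term on each side, since $\partial(sw)\in P_{e-1}^j$. So Condition (1) holds with $\eta=s\dot u$.

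Take $g_{ij}=\lambda_j\ell_0^{i-1}\ell_1^{d-i}$. Since $\lambda_j(u)=0$, for $\beta\otimes w$ in any of the summands we have
\begin{equation}\label{eq:test1}
\langle\beta\otimes w,sg_{ij}\rangle=\beta(a^{i-1}b^{d-i}sq_jw_j).
\end{equation}
This proves Condition (2).

For Condition (3), let $Y\subseteq(\C[t]/(a))^*$ consist of the functionals $\beta(a^{i-1}\,\cdot\,)$ with $\beta\in V_{ij}$. Let $Y'\subseteq P_{e-1}\simeq\C[t]/(a)$ consist of the coordinates $w_j$ of the vectors $w\in W_{ij}$. Then $Y\simeq V_{ij}/V_{i-1,j}$ and $Y'\simeq W_{ij}/W_{i,j-1}$. For a deficient pair this gives
\begin{equation}\label{eq:large}
\dim Y+\dim Y'=(e-\Delta_1r(i,j))+(e-\mu-\Delta_2r'(i,j))>e+3m.
\end{equation}
For nonzero $s\in P_m$, multiplication by $b^{d-i}sq_j$ on $\C[t]/(a)$ has rank at least $e-2m$. A bilinear form of rank at least $e-3m$ on two spaces of dimension $e$ cannot vanish on a pair of subspaces satisfying \eqref{eq:large}. Hence \eqref{eq:test1} is not identically zero on $T_{ij}$.
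\end{proof}

\subsection{The rank of the Hessian}

\begin{prop}\label{prop:Hessian}
For every obstruction $\alpha$ we have $\rk\cH_\alpha\ge(M+M_0-39N/\sqrt k)e$.
\end{prop}

\begin{proof}
For $0\le i,j\le M$ and $c\in\{0,\mu\}$, let $\cH^c_{ij}$ be the bilinear form given by Formula \eqref{eq:Hessian} on
\[
\bigl(P_{e-1+c}^i\oplus P_{de-1-c}^*\bigr)\times\bigl(P_{e-1-c}^j\oplus P_{de-1+c}^*\bigr).
\]
Let $r(i,j)=\rk\cH^0_{ij}$ and $r'(i,j)=\rk\cH^\mu_{ij}$. These functions are non-decreasing.

The ranks do not change if we let $\beta$ and $\gamma$ range over $P_{de-1+\mu}^*$. After doing so, both forms are restrictions of the form in which $v\in P_{e-1+\mu}^i$ and $w\in P_{e-1}^j$. Each is obtained from it by restricting one factor to a subspace of codimension at most $N\mu$. Hence $|r-r'|\le N\mu$.

We apply Lemma \ref{lem:count} to the set of deficient pairs. Let $V_{ij}$ be the left kernel of $\cH^0_{ij}$, let $W_{ij}$ be the right kernel of $\cH^\mu_{ij}$, and set
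\[
T_{ij}=V_{ij}\otimes W_{ij},\qquad E=P_{e+\mu}^N\oplus P_{de-1-\mu}^*.
\]
Then $\dim E\le4Ne$. For $\tau=(v,\beta)\otimes(w,\gamma)\in T_{ij}$ define
\begin{align*}
\langle\tau,g\rangle&=\alpha(g''(v,w))+\beta(g'(w))+\gamma(g'(v)),\\
[\tau,(y,\xi)]&=\xi(f''(v,w))+\alpha(f'''(y,v,w))+\beta(f''(y,w))+\gamma(f''(y,v)).
\end{align*}

\emph{Condition (1).} An element $(w,\gamma)\in W_{ij}$ satisfies $f'(w)=0$, and $\alpha(f''(v,w))+\gamma(f'(v))=0$ for all $v\in P_{e-1+\mu}^i$. So for every $s\in P_\mu$, the vector $(sw,s\gamma)$ lies in the right kernel of $\cH^0_{ij}$.

If $A$ is a complex matrix with $\mathbf yA=0$ and $A\mathbf z=0$, then $\mathbf y(\partial A)\mathbf z=\partial(\mathbf yA\mathbf z)=0$. We apply this to the matrix of $\cH^0_{ij}$ and the vectors $(v,\beta)$ and $(sw,s\gamma)$. The entries of this matrix are polynomials over $\Q$ in the coefficients of $f$, $u$ and $\alpha$. By the Leibniz rule we obtain
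\[
\langle\tau,s\dot f\rangle+[\tau,(s\dot u,s\,\partial\alpha)]=0.
\]

\emph{Condition (2).} Let $G$, $\Gamma$ and $c_x$ be as in Proposition \ref{prop:diagonal}, and take $g_{ij}=G\lambda_i\lambda_j$. Then $g_{ij}'=0$, and
\[
g_{ij}''(v,w)=G(u)\,q_iq_j\,(v_iw_j+v_jw_i).
\]
For $s\in P_m$, the polynomial $sq_iq_j(v_iw_j+v_jw_i)$ has degree at most $2e-2-m$. Therefore
\begin{equation}\label{eq:test2}
\langle\tau,sg_{ij}\rangle=\sum_{x\in\Gamma}c_x\,(sq_iq_j)(x)\,(v_iw_j+v_jw_i)(x).
\end{equation}
Let $\tau\in T_{i'j'}$. If $v_iw_j\ne0$, then $(i',j')\ge(i,j)$. If $v_jw_i\ne0$, then $j'>i'\ge j>i$, and the same conclusion holds.

\emph{Condition (3).} On $T_{ij}$ we have $v_j=0$. Let $Y\subseteq P_{e-1}$ consist of the coordinates $v_i$ of the elements of $V_{ij}$, and let $Y'\subseteq P_{e-1}$ consist of the coordinates $w_j$ of the elements of $W_{ij}$. Again $Y\simeq V_{ij}/V_{i-1,j}$ and $Y'\simeq W_{ij}/W_{i,j-1}$, so \eqref{eq:large} holds for a deficient pair. Evaluation on $\Gamma$ identifies $P_{e-1}$ with $\C^e$. For $s\ne0$, it turns \eqref{eq:test2} into a diagonal form in $(v_i,w_j)$ of rank at least $e-3m$. This form cannot vanish on $Y\times Y'$.

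There are therefore at most $4Nk$ deficient pairs. Applying Lemma \ref{lem:band} to the restrictions of $r$ and $r'$ to $\{M_0,\dots,M\}^2$, we get
\[
\rk\cH_\alpha\ge r(M,M)\ge r(M_0,M_0)+\Bigl(M-M_0-\frac{13N}{\sqrt k}\Bigr)e.
\]
Finally, the $(\beta,\gamma)$-block of $\cH^0_{M_0M_0}$ is zero, and its two off-diagonal blocks are the restriction of $D$ to $P_{e-1}^{M_0}$ and its transpose. By Proposition \ref{prop:differential}, $r(M_0,M_0)\ge2(M_0-13N/\sqrt k)e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:estimate}]
By Proposition \ref{prop:differential}, the cokernel of $D$ has dimension at most $(k+13N/\sqrt k)e$. By Proposition \ref{prop:Hessian}, the kernel of $\cH_\alpha$ has dimension at most $(2k+39N/\sqrt k)e$. By \eqref{eq:parameters}, both numbers are at most $40Ne/\sqrt k\le60Nd^{-1/4}e$.
\end{proof}

\section{Proof of Theorems \ref{thm:A} and \ref{thm:C}}\label{sec:proofs}

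\begin{proof}[Proof of Theorem \ref{thm:A}]
Write $\delta=60d^{-1/4}$, so that \eqref{eq:range} reads $N(1-\delta)>d$. If $d\ge120^4$ and $n\ge d+120d^{3/4}$, then $\delta\le1/2$ and $N>d(1+2\delta)$, which implies \eqref{eq:range}.

(1) By Theorem \ref{thm:estimate} and \eqref{eq:range}, every obstruction at every $u\in\Mor_e(\PP^1,X)$ satisfies
\[
\rk\cH_\alpha\ge(N+d-\delta N)e>2de.
\]
By Proposition \ref{prop:criterion}, the fibers of $\ev$ have pure dimension $(N-d)e$ and rational singularities. The maps $\PP^1\to\PP^n$ of degree $e$ which send $\infty$ into $X$ form a smooth $X$-scheme of relative dimension $Ne$. In it, $\Mor_e(\PP^1,X)$ is locally cut out by $de$ equations. Hence $\ev$ is flat.

(2) Let $C$ be a connected nodal curve of genus $0$. Order its components so that each one after the first meets the union of the previous ones in a single point. Fix the degrees on the components, with sum $e$. The corresponding scheme $\Mor(C,X)$ is obtained from $X$ by successive base changes of evaluation maps $\Mor_{e'}(\PP^1,X)\to X$. These maps are (FRS) by (1) if $e'>0$, and are isomorphisms if $e'=0$. By Theorem \ref{thm:Elkik}(2), the scheme $\Mor(C,X)$ has rational singularities. It has pure dimension $n-1+(N-d)e$.

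Now let $\mathcal C\to B$ be a versal family of $p$-pointed prestable curves of genus $0$, with $B$ smooth. The scheme $\Mor_B(\mathcal C,\PP^n)$ of maps of degree $e$ is smooth over $B$, of relative dimension $n+Ne$. In it, $\Mor_B(\mathcal C,X)$ is the zero scheme of a section of a vector bundle of rank $de+1$. By the previous paragraph it has codimension $de+1$ in every fiber. So it is a local complete intersection which is flat over $B$, and it has rational singularities by Theorem \ref{thm:Elkik}(2). The stable loci of these schemes form a smooth atlas of $\Mbar_{0,p}(X,e)$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Item (1) is the first assertion of Theorem \ref{thm:estimate}. For (2), present a fiber of $\ev$ as an open subscheme of $\Theta^{-1}(0)$, as in Subsection \ref{subsec:setup}. Its non-free locus is the projection of the set of critical points of $(v,\beta)\mapsto\beta(\Theta(v))$ with $\beta\ne0$ and with $v$ in this fiber. At such a point, the tangent space of the critical scheme is the kernel of the Hessian $\cH_\beta$ of the curve $u+v$. By Theorem \ref{thm:estimate}, it has dimension at most $60Nd^{-1/4}e$. It remains to add $\dim X$.
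\end{proof}

\section{Hypersurfaces of small index}\label{sec:small}

In this section $X$ is as in Theorem \ref{thm:B}. Set $\iota=n-d$, so that $\iota\ge2$ and $d\ge2\iota^2+2$. We use two known results.

\begin{thm}[\cite{RY19}]\label{thm:RY}
Let $X\subseteq\PP^n$ be a general hypersurface of degree $d\le n-2$. Then $\Mbar_{0,0}(X,e)$ is an irreducible local complete intersection of dimension $e(n-d+1)+n-4$, and the evaluation map $\Mbar_{0,1}(X,e)\to X$ is flat of relative dimension $e(n-d+1)-2$.
\end{thm}

\begin{thm}[\cite{FL81}]\label{thm:FL}
Let $\mathcal E\to\mathcal F$ be a map of vector bundles of ranks $A$ and $B$ on an irreducible projective variety $Y$, and let $0\le\rho\le\min(A,B)$. If $\mathcal E^*\otimes\mathcal F$ is ample and $\dim Y\ge(A-\rho)(B-\rho)$, then the map has rank at most $\rho$ at some point.
\end{thm}

\begin{lem}\label{lem:line}
There is a line $\Lambda\subset X$ with $h^1(T_X|_\Lambda(-1))\ge\iota$.
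\end{lem}

\begin{proof}
Let $F$ be the Fano scheme of lines on $X$, and let $\mathcal S$ be its tautological bundle of rank $2$. By Theorem \ref{thm:RY}, $\dim F=n+\iota-3$, and the lines through any point $x\in X$ form a subscheme $F_x$ of dimension $\iota-1$.

Containing a given positive-dimensional variety imposes more than $n$ conditions on Pl\"ucker hypersurfaces of degree $n$. Since $\dim X=n-1$, a general such hypersurface contains no positive-dimensional component of any $F_x$. Repeating this $\iota-1$ times and taking a component, we obtain an irreducible subvariety $F'\subseteq F$ of dimension at least $n-2$, such that only finitely many lines of $F'$ pass through any point.

The universal line over $F'$ is thus finite over $X$. So $\mathcal S^*$ is ample on $F'$, and hence so is $\mathrm{Sym}^{d-1}\mathcal S^*$. The partial derivatives of $f$ define a map $\cO^N\to\mathrm{Sym}^{d-1}\mathcal S^*$. By Subsection \ref{subsec:setup} with $e=1$, its cokernel at a line $\Lambda$ is $H^1(T_X|_\Lambda(-1))$. Apply Theorem \ref{thm:FL} with $\rho=d-\iota$, noting that
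\[
(N-\rho)(d-\rho)=(2\iota+1)\iota\le d+\iota-2=n-2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The scheme $Y=\Mor_e(\PP^1,X)$ is a $\mathrm{PGL}_2$-torsor over an open substack of $\Mbar_{0,0}(X,e)$. So it suffices to show that $Y$ does not have rational singularities. By Theorem \ref{thm:RY}, $Y$ is an irreducible local complete intersection of dimension $\chi=(\iota+1)e+n-1$.

Let $\Lambda$ be as in Lemma \ref{lem:line}. The covers of $\Lambda$ of degree $e$ form a proper closed subset $Y_0\subset Y$ of dimension $2e+1$. Let $u\in Y_0$. A summand $\cO(-b)$ of $T_X|_\Lambda$ with $b\ge1$ contributes $b$ to $h^1(T_X|_\Lambda(-1))$, and contributes $be-1\ge b(e-1)$ to $h^1(u^*T_X)$. Hence the tangent space of $Y$ at $u$ has dimension
\[
h^0(u^*T_X)=\chi+h^1(u^*T_X)\ge\chi+\iota(e-1).
\]
For $e\ge2n$, the preimage of $Y_0$ in $J_1(Y)$ therefore has dimension at least
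\[
2e+1+\chi+\iota(e-1)=2\chi+(e+2-\iota-n)\ge2\chi.
\]
If $Y$ had rational singularities, then by Theorem \ref{thm:Mustata} the scheme $J_1(Y)$ would be irreducible of dimension $2\chi$, and could not contain such a proper closed subset.
\end{proof}

\end{document}
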